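\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\1}{{\bf 1}}
\newcommand{\E}{{\mathcal E}}

\begin{document}

\title{Spectral gaps and eigenfunction mass on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a convex cocompact hyperbolic surface whose limit set has dimension $\delta$ has only finitely many resonances in $\operatorname{Re}s\ge\delta/2+\e$, as conjectured by Jakobson and Naud. We also show that every semiclassical measure on a closed hyperbolic surface is bounded below by one half of the Liouville measure. Both results follow from a fractal uncertainty principle, with the optimal exponent, for weights generated by the geodesic flow. Its proof uses Schatten norms and the shearing of nearby horocycles.
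\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. One is to obtain the conjectured essential spectral gap on convex cocompact hyperbolic surfaces. The other is to show that at least half of the mass of any high frequency eigenfunction on a closed hyperbolic surface is equidistributed. All surfaces are connected and oriented and have curvature $-1$.

We start with infinite area. Recall that the resonances are the poles of the meromorphic continuation of $\mathcal R(\la)=(-\Delta-\frac14-\la^2)^{-1}$ from the upper half plane, and that one writes $s=\frac12-i\la$. See \cite{Bor} for background.

\begin{theorem}\label{thm1}
Let $M_0$ be a nonelementary convex cocompact hyperbolic surface of infinite area, and let $\delta$ be the dimension of its limit set. For every $\e>0$ there are only finitely many resonances with $\operatorname{Re}s\ge\frac\delta2+\e$. Moreover, for $\chi\in C_0^\infty(M_0)$,
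\begin{equation}\label{res}
\|\chi\mathcal R(\la)\chi\|_{L^2\to L^2}\le C_{\chi,\e}|\la|^{-1-2\min(0,\operatorname{Im}\la)+\e}
\end{equation}
when $-\frac{1-\delta}2+\e\le\operatorname{Im}\la\le1$ and $|\la|$ is large enough.
\end{theorem}

Patterson--Sullivan theory confines the resonances to $\operatorname{Re}s\le\delta$. Naud \cite{Naud} showed that all but finitely many lie in a strictly smaller half plane. Dyatlov and Zahl \cite{DZ} reduced the problem to a fractal uncertainty principle, and Bourgain and Dyatlov \cite{BD} used this to find a strip to the left of $\operatorname{Re}s=\frac12$ for every $\delta<1$. That strip is what allows Huang, Sogge, Tao and Zhang \cite{HSTZ} to dispense with a pressure condition in their lossless Strichartz and spectral projection estimates. Its width, however, is very small and depends on more than $\delta$. For $\delta$ near $\frac12$, Cohen and Dyatlov \cite{CD} recently found explicit gaps, of size $\frac1{40}$ at $\delta=\frac12$; see also \cite{CD2}.

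Theorem~\ref{thm1} gives every gap smaller than $\frac{1-\delta}2$, which is the value predicted by Jakobson and Naud \cite{JN}. They also expect that $\frac\delta2$ cannot be lowered. We do not address that lower bound.

Our second result concerns closed surfaces. A {\em semiclassical measure} is a probability measure on $S^*M$ which is the limit of the microlocal lifts of $L^2$-normalized eigenfunctions whose eigenvalues tend to infinity. We denote the Liouville probability measure by $\mu_L$.

\begin{theorem}\label{thm2}
Every semiclassical measure $\mu$ on a closed hyperbolic surface $M$ satisfies
\begin{equation}\label{half}
\mu\ge\tfrac12\mu_L.
\end{equation}
\end{theorem}

Thus $\mu_L$ has weight at least $\frac12$ in the ergodic decomposition of $\mu$. Projecting to $M$ gives the following.

\begin{corr}
If $\phi_j$ are $L^2$-normalized eigenfunctions on $M$ whose eigenvalues tend to infinity and $\Omega\subset M$ is open, then
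$$\liminf_{j\to\infty}\int_\Omega|\phi_j|^2\ge\frac{\operatorname{Area}(\Omega)}{2\operatorname{Area}(M)}.$$
\end{corr}

Rudnick and Sarnak \cite{RS} conjectured that $\mu=\mu_L$. Lindenstrauss \cite{Lin} proved this for Hecke eigenfunctions on arithmetic surfaces, and we do not prove it in general. Without arithmetic assumptions it was known that $\mu$ has entropy at least $\frac12$, by Anantharaman and Nonnenmacher \cite{A,AN}, and that it has full support, by Dyatlov and Jin \cite{DJfull}. Both facts follow from \eqref{half}, while neither excludes that $\mu$ is singular. The constant $\frac12$ is familiar from quantum cat maps, where exactly half of the mass can lie on a periodic orbit \cite{FND}.

Let us now state the estimate behind both theorems. Let $G=PSL(2,\R)$ and let $M=\Gamma\backslash\mathbb H^2$ be closed. Write
$$u_y(z)=z+y,\qquad a_r(z)=rz.$$
We identify $S^*M$ with $\Gamma\backslash G$, the identity being the vector at $i$ which points to $0$. The geodesic flow is then $g\mapsto ga_{e^{-t}}$, and $y\mapsto gu_y$ is an unstable horocycle. The topological pressure $\Pr(f)$ is the maximum, over invariant probability measures, of the entropy plus the integral of $f$.

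Fix Lipschitz functions $V_1,V_2\ge0$ on $\Gamma\backslash G$. For $g\in G$ and $N\ge1$ set
$$v_{g,N}(x)=\exp\Bigl(-\int_{1/N}^1V_1(gu_xa_r)\frac{dr}r\Bigr),\qquad
w_{g,N}(y)=\exp\Bigl(-\int_{1/N}^1V_2(gu_ya_r)\frac{dr}r\Bigr).$$
When $N$ is a power of two, let $\I_N=\{0,\frac1N,\dots,\frac{N-1}N\}$ and consider the matrices
$$F_N(g,h)=\bigl(N^{-1/2}\,v_{g,N}(x)\,e^{iNxy}\,w_{h,N}(y)\bigr)_{x,y\in\I_N},\qquad g,h\in G.$$

\begin{theorem}\label{fup}
Let $\beta=\min_{j=1,2}\frac12\bigl(1-\Pr(-2V_j)\bigr)$. Then for every $\e>0$ we have, uniformly in $g$ and $h$,
$$\|F_N(g,h)\|_{\ell^2\to\ell^2}\le C_\e N^{-\beta+\e}.$$
\end{theorem}

The definition of the pressure gives this bound for a single row or column. The theorem says that the whole matrix is no larger. The analogous statement is false for arithmetic Cantor sets \cite{DJopen}, so the nonlinearity of the action of $\Gamma$ has to be used.

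We shall argue as follows. As in the fast Fourier transform, $F_{R^2}$ is essentially a product of two block diagonal matrices, whose blocks have the form $F_R$, with a diagonal unitary matrix in between. Moving $h$ by $O(R^{-1})$ across its horocycle leaves the blocks unchanged but alters the diagonal matrix. If the theorem failed, the leading singular vectors of the blocks would have to be spread out at most scales. A fourth moment computation then gives a power gain on average over any polynomially large family of such perturbations. On the other hand, the blocks of a suitably chosen extremal matrix supply such a family, all of whose members are extremal.

Submultiplicativity in fractal uncertainty principles goes back to Dyatlov and Jin \cite{DJopen}, and in \S4 we adapt their version \cite{DJdol} of Dolgopyat's method. The plan of playing near equality in a submultiplicative bound against exponential separation is modeled on Shmerkin \cite{Sh}. The weighted Schatten bounds that we track are of the type studied by Frank and Sabin \cite{FS}.

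In \S2 we deduce Theorems~\ref{thm1} and \ref{thm2} from Theorem~\ref{fup}. The latter is proved in \S3, apart from an elementary lemma on large values of Fourier transforms, which we leave to \S4.

We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. The operator norm is $\|\cdot\|$, the Schatten norms are $\|\cdot\|_p$, and $|S|$ is the cardinality of a finite set. Constants and factors $N^{o(1)}$ are always uniform in the base points $g,h$ and in the sets that occur.

\section{Proofs of the spectral gap and mass estimates}

We begin with some properties of the weights, which hold for $v$ as well as for $w$. Since $u_ya_r=a_ru_{y/r}$ and $V_2$ is bounded and Lipschitz,
\begin{gather}
w_{g,N}(y)\lesssim(1+N|y-y'|)^Cw_{g,N}(y'),\label{w1}\\
w_{g,RR'}(b+y/R)\approx w_{g,R}(b)\,w_{gu_ba_{1/R},R'}(y),\qquad|y|\le1.\label{w2}
\end{gather}
Clearly $w_{g,N}\approx w_{g,N'}$ if $N\approx N'$. If $\varphi$ stays in a compact subset of $G$, and $y$ and $\varphi(y)$ stay bounded, we also have
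\begin{equation}\label{w3}
w_{g\varphi,N}(y)\approx w_{g,N}(\varphi(y)).
\end{equation}
Indeed, $\varphi u_y=u_{\varphi(y)}q$ with $q$ in a compact subset of the stabilizer of $0$. Hence the two orbits approach each other exponentially fast after a bounded shift in time.

We shall often use the following remark. If $f_1$ and $f_2$ are bounded, then multiplying a kernel by $e^{if_1(x)f_2(y)}$ changes each of its Schatten norms, and its operator norm, by at most a bounded factor. This is seen by expanding the exponential. We shall call such factors {\em harmless}, along with bounded factors depending on one variable only. For instance, by \eqref{w1}, it is harmless to move the points $x$ and $y$ in $F_N$ by $O(1/N)$. For the same reason we may replace either discrete variable by a continuous one.

Next we pass to the circle. Let $k_\theta\in G$ be the rotation by $\theta$ about $i$. We identify $e^{i\theta}\in S^1$ with the boundary point $k_\theta(0)=\tan\frac\theta2$, and for $\la\ge1$ we put
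$$\tilde v_g(\theta)=v_{gk_\theta,\la}(0),\qquad\tilde w_g(\theta)=w_{gk_\theta,\la}(0).$$
For $\chi\in C^\infty(S^1\times S^1)$ vanishing near the diagonal, let
$$\mathcal B_\chi f(\theta)=\la^{1/2}\int|e^{i\theta}-e^{i\theta'}|^{2i\la}\chi(\theta,\theta')f(\theta')\,d\theta'.$$

\begin{proposition}\label{circle}
We have $\|\tilde v_g\mathcal B_\chi\tilde w_g\|_{L^2\to L^2}\le\la^{-\beta+o(1)}$, uniformly in $g$.
\end{proposition}

\begin{proof}
Using a partition of unity and Fourier series, we may replace $\chi$ by the indicator function of a product of two short, separated arcs. After a rotation, neither arc is close to $\theta=\pi$. In the variable $\tan\frac\theta2$, by \eqref{w3}, we are left with the kernel
$$\la^{1/2}v_{g,\la}(x)|x-y|^{2i\la}w_{g,\la}(y)$$
on a product of disjoint compact intervals.

Choose a power of two $R$ with $R^2\approx\la$. Write $x=c+x'/R$ and $y=b+y'/R$, where $b,c\in\mathbb Z/R$ and $x',y'\in[0,1)$. Then
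$$2\la\log|x-y|=2\la\log|c-b|+\frac{2\la}R\,\frac{x'-y'}{c-b}+E(c,x',b,y'),$$
where $E$ and all of its derivatives are bounded. We may discard $e^{iE}$ by expanding it in a Fourier series in the four variables.

By \eqref{w2}, what remains is, up to harmless factors, a composition of three operators. The first maps functions of $(b,y')$ to functions of $(b,c)$. It is a direct sum over $b$ of operators $L^2(dy')\to\ell^2$ with kernels
$$v_{g,R}(c)\,e^{iR\varphi(c)y'}\,w_{gu_ba_{1/R},R}(y'),\qquad\varphi(c)=\frac{2\la R^{-2}}{b-c}.$$
Here $\varphi$ lies in a compact subset of $G$, so that $v_{g,R}(c)\approx v_{g\varphi^{-1},R}(\varphi(c))$. The points $\varphi(c)$ are bounded and have spacing $\approx1/R$. After moving them to $\mathbb Z/R$ we obtain $O(1)$ submatrices of matrices of the form $F_R$. Thus the norm is at most $R^{-\beta+o(1)}$ by Theorem~\ref{fup}.

The second operator is multiplication by $|c-b|^{2i\la}$. The third maps functions of $(b,c)$ to functions of $(x',c)$ and is estimated in the same way as the first.
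\end{proof}

\subsection{The essential spectral gap}

Let $\Lambda\subset S^1$ be the limit set of $M_0$, and let $\Lambda(r)$ be its $r$-neighborhood. We use the following theorem of Dyatlov and Zahl \cite[Definition 1.1 and Theorem 3]{DZ}. Let $\beta_0>0$, and suppose that for every $\e>0$ there is a $\rho\in(0,1)$ such that, for all $C_1$ and $\chi$,
\begin{equation}\label{dz}
\|\1_{\Lambda(C_1\la^{-\rho})}\mathcal B_\chi\1_{\Lambda(C_1\la^{-\rho})}\|\lesssim\la^{-\beta_0+\e}.
\end{equation}
Then for every $\e>0$ there are only finitely many resonances with $\operatorname{Im}\la\ge-\beta_0+\e$, and \eqref{res} holds for $-\beta_0+\e\le\operatorname{Im}\la\le1$ and large $|\la|$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
We verify \eqref{dz} for $\beta_0=\frac{1-\delta}2$. Let $M$ be the double of the convex core $\mathcal C$ of $M_0$ along its geodesic boundary. We may assume that the convex hull of $\Lambda$ is a lift of $\mathcal C\subset M$ and contains $i$. For $A>0$ take
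$$V_1=V_2=A\operatorname{dist}(\,\cdot\,,\mathcal C),$$
regarded as a function on $S^*M$.

Let $m_A$ realize $\Pr(-2V_1)$. This pressure is nonnegative and the entropy of $m_A$ is at most one, so $\int V_1\,dm_A\le\frac12$. Hence any limit of $m_A$ as $A\to\infty$ is carried by the geodesics which stay in $\mathcal C$. The flow on this set has topological entropy $\delta$ \cite{Su}. Since entropy is upper semicontinuous, we can fix $A$ so that $\beta\ge\frac{1-\delta}2-\frac\e3$.

A ray from $i$ to a point of $\Lambda$ stays in the convex hull, and so $\tilde v_1=\tilde w_1=1$ on $\Lambda$. By \eqref{w1}, these weights are $\gtrsim\la^{-C(1-\rho)}$ on $\Lambda(C_1\la^{-\rho})$, where $C$ does not depend on $\rho$. Thus Proposition~\ref{circle} gives \eqref{dz} if $\rho$ is close enough to $1$.
\end{proof}

\subsection{Semiclassical measures}

We recall some facts about the principal series; see \cite{Kn}. Let $\pi_\pm$ be the unitary representations
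$$\pi_\pm(g)f=|(g^{-1})'|^{\frac12\pm i\la}f\circ g^{-1}$$
on $L^2(S^1,\frac{d\theta}{2\pi})$, and let $e_n=e^{in\theta}$. The raising operator sends $e_n$ to $(\frac12\pm i\la+n)e_{n+1}$. There is a unitary intertwiner $\mathcal I$ from $\pi_+$ to $\pi_-$, given by
$$\mathcal Ie_n=c_ne_n,\qquad c_0=1,\qquad\frac{c_{n+1}}{c_n}=\frac{\frac12-i\la+n}{\frac12+i\la+n}.$$
Its kernel is $C_\la|e^{i\theta}-e^{i\theta'}|^{-1+2i\la}$, defined by analytic continuation in the exponent, with $|C_\la|\approx\la^{1/2}$.

An eigenfunction $\phi$ with eigenvalue $\frac14+\la^2$, normalized in $L^2(\Gamma\backslash G,\mu_L)$, determines isometric intertwiners $\nu_\pm$ from $\pi_\pm$ to the right regular representation on this space. They satisfy $\nu_\pm e_0=\phi$ and $\nu_+=\nu_-\mathcal I$.

Call a smooth function $V$ on $\Gamma\backslash G$ {\em $K$-finite} if $V(gk_\theta)$ is a trigonometric polynomial in $\theta$ of bounded degree. For such $V$, Zelditch's form of the microlocal lift \cite{Z} is
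$$\ell_\pm(V)=\sum_k\langle V\phi,\nu_\pm e_k\rangle.$$
Along a sequence of eigenfunctions defining $\mu$ we have $\ell_+(V)\to\int V\,d\mu$. Depending on sign conventions, $\mu$ may have to be replaced here by its image under the time reversal $\iota(g)=gk_\pi$, which does not affect \eqref{half}. Since $c_k\to(-1)^k$, it follows that also $\ell_-(V\circ\iota)\to\int V\,d\mu$.

\begin{lemma}\label{lift}
Let $V$ be $K$-finite. Suppose that $f_\la\in C^\infty(S^1)$ are unit vectors such that $\|f_\la'\|=o(\la)$ and $|f_\la|^2\frac{d\theta}{2\pi}$ tends to the point mass at $0$. Then
$$\int V|\nu_\pm f_\la|^2d\mu_L=\ell_\pm(V)+o(1).$$
\end{lemma}

\begin{proof}
The numbers $V_{m,n}=\langle V\nu_\pm e_n,\nu_\pm e_m\rangle$ are bounded and vanish when $|m-n|$ is large. Integrating by parts with the raising operator gives
$$(\tfrac12\pm i\la+m)V_{m,n}-(\tfrac12\pm i\la+n)V_{m+1,n+1}=O(1).$$
Hence $V_{m+1,n+1}=V_{m,n}+O(\la^{-1})$, and $V_{n+k,n}=V_{k,0}+O(|n|/\la)$. Therefore
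$$\int V|\nu_\pm f_\la|^2d\mu_L=\sum_kV_{k,0}\int e^{ik\theta}|f_\la|^2\frac{d\theta}{2\pi}+O(\la^{-1}\|f_\la'\|),$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $V\ge0$ be $K$-finite, and take $V_2=V$ and $V_1=V\circ\iota$. The two pressures in Theorem~\ref{fup} then agree. We claim that
\begin{equation}\label{press}
2\int V\,d\mu\ge\beta=\tfrac12\bigl(1-\Pr(-2V)\bigr).
\end{equation}

Fix $\psi\in C_0^\infty((-2,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$, and let $T=\mathcal I\psi(D_\theta/\la)$. Use a smooth cutoff to split off the part of the kernel of $\mathcal I$ where $|\theta-\theta'|\le\frac1{10}$. Integration by parts shows that the Fourier coefficients of this part with $|n|\le2\la$ are $O(\la^{-\infty})$. The other part is a bounded multiple of some $\mathcal B_\chi$. Also, $\tilde w_g^{-1}\psi(D_\theta/\la)\tilde w_g$ is bounded by \eqref{w1}. So Proposition~\ref{circle} yields
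$$\|\tilde v_gT\tilde w_g\|\le\la^{-\beta+o(1)}.$$

We differentiate this bound, as in Hirschman's uncertainty principle \cite{Hi}. Let $f$ be a unit vector with frequencies in $[-\la,\la]$. By the three lines theorem, $\Theta(z)=\langle\tilde v_g^zT\tilde w_g^zf,\mathcal If\rangle$ satisfies $|\Theta(z)|\le\la^{-z(\beta-o(1))}$ for $0\le z\le1$. As $Tf=\mathcal If$ and $T^*\mathcal If=f$, we have $\Theta(0)=1$, and computing $\Theta'(0)$ gives
\begin{equation}\label{logup}
-\int\bigl(|f|^2\log\tilde w_g+|\mathcal If|^2\log\tilde v_g\bigr)\frac{d\theta}{2\pi}\ge(\beta-o(1))\log\la\,\|f\|^2.
\end{equation}
By homogeneity this holds without the normalization.

Let $\mathcal K=\sum_n\psi(2n/\la)e_n$, and define
$$f_g^\pm=\sum_n\psi(2n/\la)\,\overline{(\nu_\pm e_n)(g)}\,e_n.$$
Then $\mathcal If_g^+=f_g^-$ and $|f_g^\pm(\theta)|=|(\nu_\pm\mathcal K)(gk_\theta)|$. We apply \eqref{logup} to $f_g^+$ and integrate over $g\in\Gamma\backslash G$. By the invariance of $\mu_L$, the result is
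\begin{equation}\label{avg}
\int_{1/\la}^1\int\bigl(V_2|\nu_+\mathcal K_r^+|^2+V_1|\nu_-\mathcal K_r^-|^2\bigr)d\mu_L\frac{dr}r\ge(\beta-o(1))\log\la,
\end{equation}
where $\mathcal K_r^\pm=\pi_\pm(a_{1/r})\mathcal K/\|\mathcal K\|$.

Suppose that $\la^{-1+\e}\le r\le\la^{-\e}$. Then $\mathcal K_r^\pm$ is a bump of width $(\la r)^{-1}$, and it is $O(\la^{-\infty})$, along with its derivative, where $|\theta|\ge\la^{-\e/2}$. Since $\partial_\theta\log|a_r'|=O(|\theta|)$ near $0$, we also have $\|(\mathcal K_r^\pm)'\|\lesssim\la^{1-\e/2}$. By Lemma~\ref{lift}, the inner integral in \eqref{avg} tends to $2\int V\,d\mu$ uniformly for such $r$. The other values of $r$ contribute $O(\e\log\la)$. This proves \eqref{press}.

Now apply \eqref{press} to $tV$, $t>0$. If $m_t$ realizes $\Pr(-2tV)$, then, as its entropy is at most one,
$$2t\int V\,d\mu\ge t\int V\,dm_t.$$
When $t\to0$ the entropy of $m_t$ tends to one. Thus $m_t$ tends to the unique measure of maximal entropy, which is $\mu_L$. We conclude that $\int V\,d\mu\ge\frac12\int V\,d\mu_L$. This extends by density to all continuous $V\ge0$.
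\end{proof}

\section{The fractal uncertainty principle}

In this section we prove Theorem~\ref{fup}. All of the scales $N,R,\dots$ will be powers of two. Let $\alpha$ be the largest number such that
$$\|F_N(g,h)\|\le N^{-\alpha+o(1)}.$$
We assume that $\alpha<\beta$, and we fix $\gamma\in(0,1)$ with $\alpha+\gamma<\beta$.

The points $gu_y$, $y\in\I_N$, can be divided into $O(1)$ sets which are $(\log N,\e_0)$-separated for the geodesic flow. By the description of the pressure through separated sets, $\sum_yw_{g,N}(y)^2\le N^{\Pr(-2V_2)+o(1)}$, and similarly for $v$. Since the weights are at most one,
\begin{equation}\label{row}
\text{each row and each column of }F_N\text{ has norm }\lesssim N^{-\alpha-\gamma}.
\end{equation}

Put $p=10^5\gamma^{-3}$. Let $\alpha_p$ be the largest number such that
\begin{equation}\label{alphap}
\|\1_SF_N(g,h)\|_p^p\le|S|\,N^{-p\alpha_p+o(1)}\quad\text{for all }S\subset\I_N.
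\end{equation}
As $\1_SF_N$ has rank at most $|S|\le N$, we have $\alpha\le\alpha_p\le\alpha+\frac1p$. We shall reach a contradiction by showing that the exponent in \eqref{alphap} cannot be attained.

\subsection{Factorization and Schatten norms}

Let $N=R_1R_2$, and write $x,y\in\I_N$ as
$$x=c+\frac{x'}{R_1},\quad y=b+\frac{y'}{R_2},\qquad c,y'\in\I_{R_1},\quad b,x'\in\I_{R_2}.$$
Then $Nxy=Ncb+R_1cy'+R_2x'b+x'y'$. Define
$$g_c=gu_ca_{1/R_1},\quad h_b=hu_ba_{1/R_2},\qquad A_b=F_{R_1}(g,h_b),\quad B_c=F_{R_2}(g_c,h).$$
Thus $A=\bigoplus_bA_b$ maps functions of $(b,y')$ to functions of $z=(b,c)$, and $B=\bigoplus_cB_c$ maps these to functions of $(x',c)$. Let $D$ be multiplication by $e^{iNcb}$.

For $S\subset\I_N$ let $S_c=\{x':c+x'/R_1\in S\}$ and $\bar S=\{c:S_c\ne\emptyset\}$. For $Y\subset\I_{R_2}$ let $\1_Y$ be the restriction to $b\in Y$. By \eqref{w2}, $F_N$ and $BDA$ differ by harmless factors, so that
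\begin{equation}\label{fact}
\|\1_SF_N\1_Y\|_q\approx\|\1_SBDA\1_Y\|_q,\qquad1\le q\le\infty.
\end{equation}
In particular,
\begin{equation}\label{sub}
\|\1_SF_N\1_Y\|\lesssim\max_c\|\1_{S_c}B_c\1_Y\|\cdot\max_b\|\1_{\bar S}A_b\|.
\end{equation}
If we estimate $B_c\1_Y$ by its Hilbert--Schmidt norm and use \eqref{row}, we get
\begin{equation}\label{few}
\|F_N\1_Y\|\le N^{-\alpha+o(1)}|Y|^{1/2}R_2^{-\gamma}.
\end{equation}

The norm also drops if we keep only those rows at which the Fourier transform of a diffuse measure is large. We postpone the proof of this to \S4.

\begin{lemma}\label{large}
Given $\kappa\in(0,1)$ and $C_0\ge1$, there is an $\eta_0>0$ such that the following holds for large $R$. Let $\tau$ be a probability measure on $[-C_0,C_0]$ which gives mass at most $R^{-\kappa}$ to every interval of length $1/R$. For $c\in\R$ let
$$\Sigma=\Bigl\{x\in\I_R:\ \Bigl|\int e^{iR(x-c)t}d\tau(t)\Bigr|\ge R^{-\eta_0}\Bigr\}.$$
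Then $\|\1_\Sigma F_R(g,h)\|\le R^{-\alpha-\gamma\kappa/8}$.
\end{lemma}

We shall need an analog of \eqref{sub} for Schatten norms, in a form which isolates the diagonal factor. For nonempty $S$ and $Y$ put
\begin{equation}\label{K}
K(S,Y)=\max_{b\in Y,\ \emptyset\ne S'\subset\bar S}\frac{\|\1_{S'}A_b\|_p^p}{|S'|}\cdot\sum_c\|\1_{S_c}B_c\|_p^p.
\end{equation}
By \eqref{alphap}, $K(S,Y)\le|S|N^{-p\alpha_p+o(1)}$.

\begin{lemma}\label{dec}
There is a collection of $O(\log^3N)$ quadruples $(s_A,s_B,P,Q)$, where $s_A,s_B>0$ and $P=\bigoplus_cP_c$, $Q=\bigoplus_bQ_b$ are nonzero orthogonal projections on functions of $z=(b,c)$, with the following properties.
\begin{enumerate}
\item[(i)] For every set $Z$, $\|\1_ZP_c\|\le\|B_c\1_Z\|/s_B$ and $\|\1_ZQ_b\|\le\|\1_ZA_b\|/s_A$.
\item[(ii)] $(s_As_B)^p\sum_zP(z,z)Q(z,z)\lesssim K(S,Y)$.
\item[(iii)] For every diagonal unitary matrix $U$,
$$\|\1_SBUA\1_Y\|_p^p\le N^{o(1)}\sum(s_As_B)^p\|PUQ\|_p^p+N^{-p\alpha_p-1},$$
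where the sum is over the collection.
\end{enumerate}
Consequently,
\begin{equation}\label{chain}
\|\1_SF_N\1_Y\|_p^p\lesssim N^{o(1)}K(S,Y)+N^{-p\alpha_p-1}.
\end{equation}
\end{lemma}

\begin{proof}
We make three dyadic decompositions. First, let $P$ project onto the right singular vectors of $\1_SB$ with singular values in $[s_B,2s_B)$. Next, let $\Omega=\{z:\theta\le P(z,z)<2\theta\}$. Finally, let $Q$ project onto the left singular vectors of $\1_\Omega A\1_Y$ with singular values in $[s_A,2s_A)$. The projections inherit the block structure of $B$ and $A$, and $Q=\1_\Omega Q$.

Property (i) is immediate. Since $U$ commutes with $\1_\Omega$, (iii) follows from the triangle inequality. Here the terms in which $s_A$, $s_B$ or $\theta$ is less than $N^{-C}$, with $C$ large, go into the error.

Each slice $\Omega_b=\{c:(b,c)\in\Omega\}$ is contained in $\bar S$, and
$$s_A^p\operatorname{tr}Q\le\sum_{b\in Y}\|\1_{\Omega_b}A_b\|_p^p,\qquad
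s_B^p\,\theta|\Omega|\le s_B^p\operatorname{tr}P\le\sum_c\|\1_{S_c}B_c\|_p^p.$$
Since $\sum_zP(z,z)Q(z,z)\le2\theta\operatorname{tr}Q$, this gives (ii).

Finally, $P(z,z')Q(z',z)=0$ unless $z=z'$, and so
$$\|PUQ\|_p^p\le\|PUQ\|_2^2=\sum_zP(z,z)Q(z,z).$$
With \eqref{fact}, this yields \eqref{chain}.
\end{proof}

\subsection{Averaging over nearby horocycles}

We shall now improve the last step of this proof by averaging. We parametrize the stabilizer of $0$, which is transverse to the horocycles, by
$$\varphi_e(y)=\frac{(1+e_1)y}{1+e_2y},\qquad e=(e_1,e_2).$$

\begin{proposition}\label{core}
Given $C_0\ge1$, there is an $\eta_1>0$ such that the following holds for large $N=R^2$. Let $\E\subset\{|e|\le C_0/R\}$ be $(C_0R^2)^{-1}$-separated, with $|\E|\ge R^{\gamma/5}$. For $e\in\E$ let $h^e=h\varphi_e^{-1}u_{s_e}$, where $|s_e|\le1$. Then for every $g$ and every $S\subset\I_N$,
$$\frac1{|\E|}\sum_{e\in\E}\|\1_SF_N(g,h^e)\|_p^p\le|S|\,N^{-p\alpha_p-\eta_1}.$$
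\end{proposition}

\begin{proof}
Let us first see that $e$ only affects the diagonal factor. Given a column $y_0\in\I_N$, choose $y\in\mathbb Z/N$ nearest to $\varphi_e^{-1}(y_0+s_e)$. Then $y\in[-2,3)$, each $y$ occurs at most twice, and, by \eqref{w1} and \eqref{w3},
$$y_0=\varphi_e(y)-s_e+O(1/N),\qquad w_{h^e,N}(y_0)\approx w_{h,N}(y).$$
So it suffices to treat, for $j=-2,\dots,2$, the matrix
$$N^{-1/2}v_{g,N}(x)e^{iNx\varphi_e(y)}w_{h,N}(y),\qquad x\in S,\quad y\in j+\I_N.$$
The function $\chi_e(y)=\varphi_e(y)-y$ is $O(1/R)$ in $C^1([-2,3])$. If $x=c+x'/R$ and $y=j+b+y'/R$, then
$$Nx\chi_e(y)=Nc\chi_e(j+b)+x'\cdot R\chi_e(j+b)+x\cdot N\bigl(\chi_e(y)-\chi_e(j+b)\bigr),$$
and the last two terms give harmless factors. Thus we need to estimate the average of $\|\1_SBU_eA\|_p^p$, where
$$U_e=De^{iNc\chi_e(j+b)},$$
and $A$, $B$ are the factors of $F_N(g,hu_j)$ for $R_1=R_2=R$. The latter do not depend on $e$.

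We apply Lemma~\ref{dec} with $Y=\I_R$. Since $\|PU_eQ\|_p^p\le N$, we may ignore the terms with $s_As_B\le N^{-\alpha_p-2/p}$. As $s_A,s_B\le R^{-\alpha+o(1)}$, the remaining ones satisfy
\begin{equation}\label{top}
s_A,\ s_B\ge R^{-\alpha-7/p}.
\end{equation}
Moreover, $\|PU_eQ\|_p^p\le\|PU_eQ\|_4^4$. By (ii), it is therefore enough to show that for some $\eta>0$
\begin{equation}\label{goal}
\frac1{|\E|}\sum_e\|PU_eQ\|_4^4\lesssim R^{-\eta}\sum_zP(z,z)Q(z,z).
\end{equation}

Because of the block structure, $\|PU_eQ\|_4^4=\operatorname{tr}(QU_e^*PU_e)^2$ is a sum over rectangles. It equals
$$\sum_{b,b',c,c'}Q_b(c,c')P_{c'}(b,b')Q_{b'}(c',c)P_c(b',b)\,e^{iN(c-c')(b-b')}e^{iR(c-c')t_e(b,b')},$$
where $t_e(b,b')=R(\chi_e(j+b)-\chi_e(j+b'))$ is bounded. Let $\tau_{b,b'}$ be the distribution of $t_e(b,b')$ when $e$ is uniform in $\E$, and put
$$\Xi(b,c,b',c')=\Bigl|\int e^{iR(c-c')t}d\tau_{b,b'}(t)\Bigr|\le1.$$
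This is symmetric under the exchange of $(b,c)$ and $(b',c')$. Hence, by the Cauchy--Schwarz inequality, the left side of \eqref{goal} is at most
$$\sum_{b,b',c,c'}\Xi\,|Q_b(c',c)|^2|P_c(b',b)|^2=\sum_zP(z,z)Q(z,z)\iint\Xi\,dm_A(c')\,dm_B(b').$$
Here, for each $z=(b,c)$ which contributes,
$$m_A(c')=\frac{|Q_b(c',c)|^2}{Q_b(c,c)},\qquad m_B(b')=\frac{|P_c(b',b)|^2}{P_c(b,b)}$$
are probability measures. We fix $z$ and show that the double integral is $O(R^{-\eta})$.

The two measures are squared moduli of unit vectors in the ranges of $Q_b$ and $P_c$. So (i) and \eqref{top} give
\begin{equation}\label{spread}
m_A(Z)\le R^{2\alpha+14/p}\|\1_ZA_b\|^2,\qquad m_B(Z)\le R^{2\alpha+14/p}\|B_c\1_Z\|^2.
\end{equation}
Put $\varrho=R^{-\gamma/50}$ and $\kappa=\gamma^2/200$. If we apply \eqref{few} to $B_c$ with $R_2\approx1/\varrho$, we find that
\begin{equation}\label{mB}
m_B(J)\le R^{14/p+o(1)}\varrho^{2\gamma}\le R^{-4\kappa}\quad\text{for intervals }J\text{ of length }2\varrho.
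\end{equation}

We use this to show that most $\tau_{b,b'}$ are diffuse. The pairs $(e,e')$ with $|e-e'|\le R^{-2+\gamma/20}$ form a proportion $O(R^{-\gamma/10})$ of $\E^2$. Consider any other pair. In $C^2([-2,3])$ we have
\begin{equation}\label{quad}
(\chi_e-\chi_{e'})(y)=(e_1-e_1')y-(e_2-e_2')y^2+O(|e-e'|/R).
\end{equation}
Let $Z$ be the set of $b'$ with $|t_e(b,b')-t_{e'}(b,b')|\le1/R$. Suppose that $b',b''\in Z$ and that $b,b',b''$ are pairwise at least $\varrho$ apart. Then the first and second divided differences of $\chi_e-\chi_{e'}$ at $j+b$, $j+b'$, $j+b''$ are $O(R^{-2}\varrho^{-2})$. By \eqref{quad} this forces $|e-e'|\lesssim R^{-2+\gamma/25}$, which is false. Hence $Z$ lies in two intervals of length $2\varrho$, and \eqref{mB} gives
$$\int(\tau_{b,b'}\times\tau_{b,b'})\bigl\{|t-t'|\le1/R\bigr\}\,dm_B(b')\lesssim R^{-4\kappa}.$$

It follows that, outside a set of $b'$ of measure $O(R^{-2\kappa})$, the measure $\tau_{b,b'}$ satisfies the hypothesis of Lemma~\ref{large}. For such $b'$, that lemma and \eqref{spread} yield
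$$m_A\{c':\Xi\ge R^{-\eta_0}\}\le R^{14/p-\gamma\kappa/4}\le R^{-\gamma\kappa/8},$$
by our choice of $p$. So the double integral is $O(R^{-2\kappa}+R^{-\gamma\kappa/8}+R^{-\eta_0})$, which proves \eqref{goal}.
\end{proof}

The blocks of $F_{R^2}$ are attached to the points $h_b=hu_ba_{1/R}$, which lie along a horocycle of length $R$. The discreteness of $\Gamma$ allows us to apply Proposition~\ref{core} to them.

\begin{proposition}\label{count}
There is an $\eta_2>0$ such that, for large $R$, all $g,h$ and all nonempty $S\subset\I_R$, the set
$$Y=\bigl\{b\in\I_R:\ \|\1_SF_R(g,h_b)\|_p^p\ge|S|\,R^{-p\alpha_p-\eta_2}\bigr\}$$
has at most $R^\gamma$ elements.
\end{proposition}

\begin{proof}
Suppose that $|Y|>R^\gamma$. Since $\Gamma\backslash G$ is compact, there is an $h_*$ such that, for a fixed proportion of $b\in Y$,
$$h_b=\omega_bh_*\varphi_{e(b)}^{-1}u_{s(b)},\qquad\omega_b\in\Gamma,\quad|e(b)|\le\tfrac1{10},\quad|s(b)|\le1.$$
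We have $h_{b'}=h_bu_{R(b'-b)}$. Therefore $\omega_b^{-1}\omega_{b'}$ is conjugate to
$$u_\ell\,\varphi_{e(b')}\varphi_{e(b)}^{-1},\qquad\ell=R(b'-b)+s(b)-s(b'),$$
whose trace is $2+O(R|e(b)-e(b')|)$ up to sign. The traces of the nontrivial elements of $\Gamma$ are bounded away from $\pm2$. So if $R|e(b)-e(b')|$ is small, this element is the identity, whence $\ell=0$ and $|b-b'|\le2/R$.

Let $\mathcal N(T)$ be the number of dyadic squares of side $1/T$ which contain some $e(b)$. We have just shown that $\mathcal N(R)\gtrsim R^\gamma$. Let $T_0=R$, let $T_{k+1}$ be the largest power of two with $T_{k+1}^2\le T_k$, and stop as soon as $T_k<R^{\gamma/4}$. This takes $O(1)$ steps. If $\mathcal N(T_{k+1}^2)\le T_{k+1}^{\gamma/4}\mathcal N(T_{k+1})$ at every step, then $\mathcal N(R)\lesssim R^{\gamma/2}R^{\gamma/4}$, which is impossible.

Thus there are a $T$ with $R^{\gamma/4}\lesssim T^2\le R$ and a set $Y'\subset Y$ with $|Y'|\gtrsim T^{\gamma/4}$ such that the points $e(b)$, $b\in Y'$, are $T^{-2}$-separated and lie in a square of side $1/T$. Replace $h_*$ by $h_*\varphi_{e(b_0)}^{-1}$ for some $b_0\in Y'$. This changes the parameters $e(b)$ by a bi-Lipschitz map, and afterwards Proposition~\ref{core} applies to them with $N=T^2$.

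By \eqref{chain} with $R_2=T^2$ and $R_1=R/T^2$,
$$\|\1_SF_R(g,h_b)\|_p^p\lesssim R^{o(1)}R_1^{-p\alpha_p}\sum_c\|\1_{S_c}F_{T^2}(g_c,h_b)\|_p^p+R^{-p\alpha_p-1}.$$
The average of the right side over $b\in Y'$ is at most $|S|R^{-p\alpha_p+o(1)}(T^{-2\eta_1}+R^{-1})$. This contradicts $Y'\subset Y$ if $\eta_2<\min(1,\gamma\eta_1/4)$.
\end{proof}

\subsection{End of the proof}

In \eqref{K}, different blocks $A_b$ may be tested on different sets $S'$, while Proposition~\ref{count} concerns one set. We overcome this by working with extremal sets which are as small as possible.

Consider the numbers $d\in[0,1]$ for which there is a sequence of $(N,g,h,S)$, $N\to\infty$, with
\begin{equation}\label{ext}
|S|=N^{d+o(1)},\qquad\|\1_SF_N(g,h)\|_p^p=N^{d-p\alpha_p+o(1)}.
\end{equation}
They form a nonempty set by the definition of $\alpha_p$, and this set is closed by a diagonal argument. From now on $d$ is its least element. Then for each $\eta>0$ there is an $\eta'>0$ such that, for large $N$,
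\begin{equation}\label{min}
\|\1_SF_N\|_p^p\le|S|\,N^{-p\alpha_p-\eta'}\quad\text{if }|S|\le N^{d-\eta}.
\end{equation}

Take a sequence as in \eqref{ext}. By \eqref{chain} with $R_1=2$, we may pass from $N$ to $N/2$ if necessary and assume that $N=R^2$. We factor with $R_1=R_2=R$. After splitting $S$ into $O(\log N)$ parts and keeping one of them, we may also assume that the nonempty $S_c$ have comparable sizes. In view of \eqref{alphap}, neither reduction changes \eqref{ext}.

By \eqref{chain} and \eqref{alphap}, some $c\in\bar S$ satisfies $\|\1_{S_c}B_c\|_p^p\ge|S_c|R^{-p\alpha_p-o(1)}$. So \eqref{min} gives $|S_c|\ge R^{d-o(1)}$, and hence
\begin{equation}\label{Sbar}
|\bar S|\le R^{d+o(1)}.
\end{equation}

Let $Y$ be the set which Proposition~\ref{count} associates to $\bar S$. By \eqref{few}, $\|F_N\1_Y\|\le N^{-\alpha-\gamma/4+o(1)}$. Since $\alpha_p\le\alpha+\frac1p$, it follows that
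\begin{equation}\label{end1}
\|\1_SF_N\1_Y\|_p^p\le|S|\,N^{-p\alpha_p-1}.
\end{equation}

Now let $b\notin Y$ and $S'\subset\bar S$. If $|S'|\ge R^{-\eta_2/2}|\bar S|$, then
$$\|\1_{S'}A_b\|_p^p\le\|\1_{\bar S}A_b\|_p^p\le|S'|\,R^{-p\alpha_p-\eta_2/2}.$$
Otherwise $|S'|\le R^{d-\eta_2/3}$ by \eqref{Sbar}, and \eqref{min} gives a fixed power gain as well. Thus \eqref{chain} shows that, for some $\eta_3>0$,
$$\|\1_SF_N(1-\1_Y)\|_p^p\le|S|\,N^{-p\alpha_p-\eta_3}.$$
Together with \eqref{end1}, this contradicts \eqref{ext}. Hence $\alpha\ge\beta$, and the proof of Theorem~\ref{fup} is complete except for Lemma~\ref{large}.

\section{Large values of Fourier transforms}

Let $L\ge16$ be a power of two with $L^{\kappa/8}\ge5$, and let $n=\lfloor\log_LR\rfloor$. A {\em cell} of level $j$ is an interval $[kL^{-j},(k+1)L^{-j})$, and its {\em children} are the cells of level $j+1$ which it contains. We write $|I|$ for the length of a cell and $t_I$ for its left endpoint. A set is {\em thin} at level $j\in\{0,\dots,n-1\}$ if it meets at most one child of each cell of that level.

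\begin{lemma}\label{thin}
If $\eta_0=\eta_0(\kappa,L)>0$ is small enough and $R$ is large, then the set $\Sigma$ in Lemma~\ref{large} is a union of at most $4^n$ sets, each of which is thin at $\kappa n/4$ or more levels.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{large}]
Suppose that $S$ is thin at $m$ levels. We apply \eqref{sub} $n$ times with $R_1=L$. Each level contributes a factor $C_\e L^{-\alpha+\e}$. At a thin level only one row is involved, and by \eqref{row} the factor is $CL^{-\alpha-\gamma}$. Thus
$$\|\1_SF_R\|\le C_L(C_\e L^{-\alpha+\e})^nL^{-\gamma m}.$$
Take $\e=\gamma\kappa/32$ and fix $L$ so large that $4C_\e\le L^\e$. Summing over the sets in Lemma~\ref{thin} gives the result.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{thin}]
After dilating $t$ by $R/L^n$, the phase becomes $L^n(x-c)t$. The measure $\tau$ is then supported in $[-C_0L,C_0L]$, and it gives mass at most $L^{-\kappa n}$ to cells of level $n$. Below we only consider cells $I$ with $\tau(I)>0$. For a child $I'$ of $I$ we put $p_{I'}=\tau(I')/\tau(I)$.

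Call $I$ {\em spread} if it has children $I_1,I_2$ with
$$p_{I_1},p_{I_2}\ge L^{-2},\qquad|t_{I_1}-t_{I_2}|\ge10|I|/L.$$
We always have $\sum p_{I'}^{1/2}\le L^{1/2}$. If $I$ is not spread, then at most ten children have $p_{I'}\ge L^{-2}$, and so $\sum p_{I'}^{1/2}\le5$. For $I$ of level $n$, let $s(I)$ be the number of its spread ancestors of levels $1,\dots,n-1$. Multiplying these inequalities gives
$$\sum_I\tau(I)^{1/2}L^{-s(I)/2}\lesssim5^n.$$
Consequently,
\begin{equation}\label{fewspread}
\sum_{s(I)\le\kappa n/2}\tau(I)\lesssim5^nL^{\kappa n/4}L^{-\kappa n/2}\le L^{-\kappa n/8}.
\end{equation}

Next, define
$$\Phi_I(x)=\frac1{\tau(I)}\int_Ie^{iL^n(x(t-t_I)-ct)}d\tau(t),\qquad
\mathcal M(I,J)=\sup_{x\in J}\max\Bigl(|\Phi_I(x)|,\frac{|\Phi_I'(x)|}{2L^n|I|}\Bigr).$$
Clearly $\mathcal M\le1$. Let $I$ have level $n-j$ and $J$ have level $j$, so that $L^n|I||J|=1$, and put $H=\sum p_{I'}\mathcal M(I',J)^2$. We have
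$$\Phi_I=\sum p_{I'}\zeta_{I'},\qquad\zeta_{I'}(x)=e^{iL^nx(t_{I'}-t_I)}\Phi_{I'}(x).$$
Hence, on $J$,
\begin{equation}\label{step0}
|\Phi_I|\le H^{1/2},\qquad\frac{|\Phi_I'|}{2L^n|I|}\le\Bigl(\frac12+\frac1L\Bigr)H^{1/2}.
\end{equation}
We claim that there is an $\e_1=\e_1(L)>0$ such that, if $I$ is spread and $J_1,J_2$ are distinct nonadjacent children of $J$, then
\begin{equation}\label{step}
\min_{k=1,2}\mathcal M(I,J_k)^2\le(1-\e_1)H.
\end{equation}

Suppose not, and normalize so that $H=1$. By \eqref{step0} there are points $x_k\in J_k$ with $|\Phi_I(x_k)|^2\ge1-\e_1$. At these points
$$\sum p_{I'}\bigl(\mathcal M(I',J)^2-|\zeta_{I'}|^2\bigr)+\sum p_{I'}|\zeta_{I'}-\Phi_I|^2=1-|\Phi_I|^2\le\e_1.$$
Thus, up to errors $O(L\sqrt{\e_1})$, we have $\zeta_{I_1}(x_k)=\zeta_{I_2}(x_k)$ and $|\zeta_{I_l}(x_k)|=\mathcal M(I_l,J)=1$ for $k,l=1,2$. Let
$$\vartheta=L^n|x_1-x_2|\,|I|/L\ge L^{-2},\qquad\vartheta'=L^n|x_1-x_2|\,|t_{I_1}-t_{I_2}|\in[10\vartheta,1].$$
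Each $\Phi_{I_l}$ changes by at most $2\vartheta\mathcal M(I_l,J)$ between $x_1$ and $x_2$. Therefore
$$9\vartheta\le|e^{i\vartheta'}-1|\le4\vartheta+O(L\sqrt{\e_1}).$$
This is impossible for small $\e_1$, which proves \eqref{step}.

We now decompose $\Sigma$. First split it into $2^n$ sets according to the parities of the first $n$ digits in base $L$, so that no set meets two adjacent children of a cell. Then, for $j=n-1,\dots,0$ in this order, split each set in two, according to whether the cell of level $j$ has one or several children meeting it. Each split keeps whole cells of level $j$ together, and so does not disturb the finer levels. We obtain at most $4^n$ sets. At each level such a set is either thin or {\em branching}, meaning that it meets two nonadjacent children of every cell which it meets.

Suppose that one of these sets, $S$, is thin at fewer than $\kappa n/4$ levels. Choose random cells $J^0\supset\dots\supset J^n$ meeting $S$ by selecting, at each branching level, one of two nonadjacent children with equal probability. For $I$ of level $n+1-j$, let $E_j(I)$ be the expectation of $\mathcal M(I,J^j)^2$. By \eqref{step0}, for $1\le j\le n-1$ and $I$ of level $n-j$,
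$$E_{j+1}(I)\le\sum p_{I'}E_j(I').$$
By \eqref{step}, the right side may be multiplied by $1-\e_1/2$ if $I$ is spread and $j$ is a branching level. Since $J^n$ always contains a point of $\Sigma$, iteration and \eqref{fewspread} give
\begin{align*}
R^{-2\eta_0}\le\sum_{I\text{ of level }1}\tau(I)E_n(I)
&\le\sum_{I\text{ of level }n}\tau(I)(1-\e_1/2)^{\max(0,\,s(I)-\kappa n/4)}\\
&\lesssim L^{-\kappa n/8}+(1-\e_1/2)^{\kappa n/4}.
\end{align*}
This fails for large $R$ if $\eta_0$ is small in terms of $\kappa$ and $L$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} N. Anantharaman, Entropy and the localization of eigenfunctions, {\em Ann. of Math.} 168 (2008).

\bibitem{AN} N. Anantharaman and S. Nonnenmacher, Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold, {\em Ann. Inst. Fourier} 57 (2007).

\bibitem{Bor} D. Borthwick, {\em Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

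\bibitem{BD} J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, {\em Ann. of Math.} 187 (2018).

\bibitem{CD} A. Cohen and S. Dyatlov, A $1/40$ spectral gap for surfaces with $\delta=1/2$, arXiv:2609.30261.

\bibitem{CD2} A. Cohen and S. Dyatlov, Nonlinear uncertainty principle, arXiv:2610.37549.

\bibitem{DJopen} S. Dyatlov and L. Jin, Resonances for open quantum maps and a fractal uncertainty principle, {\em Comm. Math. Phys.} 354 (2017).

\bibitem{DJdol} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal uncertainty principle, {\em Anal. PDE} 11 (2018).

\bibitem{DJfull} S. Dyatlov and L. Jin, Semiclassical measures on hyperbolic surfaces have full support, {\em Acta Math.} 220 (2018).

\bibitem{DZ} S. Dyatlov and J. Zahl, Spectral gaps, additive energy, and a fractal uncertainty principle, {\em Geom. Funct. Anal.} 26 (2016).

\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, Scarred eigenstates for quantum cat maps of minimal periods, {\em Comm. Math. Phys.} 239 (2003).

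\bibitem{FS} R. L. Frank and J. Sabin, Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates, {\em Amer. J. Math.} 139 (2017).

\bibitem{Hi} I. I. Hirschman, A note on entropy, {\em Amer. J. Math.} 79 (1957).

\bibitem{HSTZ} X. Huang, C. D. Sogge, Z. Tao and Z. Zhang, Lossless Strichartz and spectral projection estimates on unbounded manifolds, arXiv:2504.07238.

\bibitem{JN} D. Jakobson and F. Naud, On the critical line of convex co-compact hyperbolic surfaces, {\em Geom. Funct. Anal.} 22 (2012).

\bibitem{Kn} A. W. Knapp, {\em Representation theory of semisimple groups}, Princeton University Press, 1986.

\bibitem{Lin} E. Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity, {\em Ann. of Math.} 163 (2006).

\bibitem{Naud} F. Naud, Expanding maps on Cantor sets and analytic continuation of zeta functions, {\em Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

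\bibitem{RS} Z. Rudnick and P. Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds, {\em Comm. Math. Phys.} 161 (1994).

\bibitem{Sh} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, {\em Ann. of Math.} 189 (2019).

\bibitem{Su} D. Sullivan, Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups, {\em Acta Math.} 153 (1984).

\bibitem{Z} S. Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic surfaces, {\em Duke Math. J.} 55 (1987).

\end{thebibliography}

\end{document}
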